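\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Split}{\mathsf{Split}}
\newcommand{\Recenter}{\mathsf{Recenter}}
\newcommand{\Enrich}{\mathsf{Enrich}}
\newcommand{\Challenge}{\mathsf{Challenge}}

\title{Agnostic Maximum Likelihood for Gaussian Mixtures\\ with $k^\eps$ Regret}
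\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gaussian mixtures are routinely fitted by maximum likelihood to data that no mixture generated. We study how closely an efficient algorithm can match the likelihood of the best mixture of $k$ spherical Gaussians, given samples from an arbitrary distribution on $\R^d$, if it may output any density. For every $\eps>0$, we give an algorithm whose expected log-loss exceeds that of the best mixture by $O_\eps(k^\eps)$, independently of the dimension. It runs in time $d^{O(1/\eps)}k^{O(1/\eps^2)}$, up to factors polylogarithmic in the scale of the data. In quasi-polynomial time the excess loss is polylogarithmic in $k$. We also show that statistical query algorithms need complexity $d^{\Omega(1/\eps)}$ to reach excess loss $k^\eps$, which matches the exponent of $d$ up to a constant factor.

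The algorithm rests on a dichotomy for arbitrary point sets. Either a low-degree polynomial yields a better density outright, or contracting a Hermite moment tensor against a few data points reveals a region in which an unknown cluster is polynomially more frequent. No convex relaxation is used.
\end{abstract}

\section{Introduction}

The algorithmic theory of Gaussian mixtures mostly assumes that the data come from a mixture, perhaps after a small fraction is corrupted. Maximum likelihood needs no such assumption. For any distribution $\D$, it asks for the mixture $p$ of smallest log-loss $\E_{x\sim\D}[-\log p(x)]$. Exact optimization is NP-hard even for spherical components \cite{TD18}. For prediction, compression or anomaly detection, however, there is no need for the output to be a mixture. We therefore allow any density $q$, and measure its \emph{regret}
\[
\sup_p\ \E_{x\sim\D}\Big[\log\frac{p(x)}{q(x)}\Big],
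\]
where $p$ ranges over mixtures of $k$ spherical Gaussians.

In high dimension this is a demanding objective. Squared distances to the nearest center are typically of order $d$ times the variance, so a $1+\eta$ approximation of a clustering cost still leaves regret of order $\eta d$. The closest published guarantee we know of concerns the analogous problem for sets. Gao, Shan, Srinivas and Vijayaraghavan \cite{GSSV25} cover a prescribed mass of an arbitrary distribution by a set whose log-volume is within $d^{1/2+o(1)}$ of that of the best union of $k=O(1)$ balls.

Growing $k$ raises a second difficulty. A cluster of mass $1/k$ can sit at distance $\Omega(\sqrt k)$ from the mean without affecting the covariance, and missing it costs $\Omega(k)$ on each of its points. When the data do come from a mixture, higher moments overcome the corresponding obstacle and reduce the separation needed for clustering to $k^\eps$ \cite{HL18,KSS18,DKS18}. Those arguments use the Gaussian moments of each cluster, and an arbitrary distribution offers no such bounds. This leads to the question:
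\begin{center}
\emph{Is regret $k^\eps$ achievable in polynomial time on arbitrary data?}
\end{center}

\subsection{Our results}

We show that it is. Some lower bound on the variances is needed for likelihoods to be bounded. We normalize it to $1$, and let $R$ bound the standard deviations and $\E_\D\norm{x}$.

\begin{theorem}[informal, cf.\ Theorem~\ref{thm:main}]
For every $\eps\in(0,1]$, there is an algorithm which, given samples from any such $\D$, outputs with high probability a density of regret $O(\eps^{-30}k^\eps)$. It runs in time
\[
d^{O(1/\eps)}\,k^{O(1/\eps^2)}\,\mathrm{polylog}(R).
\]
\end{theorem}

Taking $\eps=\Theta(1/\log k)$ gives regret $\mathrm{polylog}(k)$ in time $d^{O(\log k)}k^{O(\log^2k)}$. We have not optimized any constant. The tradeoff between the exponents of $k$ and $d$ is the best possible for statistical query (SQ) algorithms.

\begin{theorem}[informal, cf.\ Theorem~\ref{thm:sq}]
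Let $t\ge2$, let $k$ be large in terms of $t$, and let $d$ be large in terms of both. An SQ algorithm with regret below $c_tk^{2/t}$ needs tolerance smaller than $d^{-t/8}$ or more than $\exp(d^{1/5})$ queries.
\end{theorem}

As usual, this is a lower bound in a restricted model; our own algorithm uses individual samples.

The upper bound follows from a statement that does not mention mixtures (Proposition~\ref{prop:dom}). For any $\alpha$ we compute one density $q$ such that \emph{every} spherical Gaussian is at most $\exp(O_\eps(\alpha^{-\eps}))\,q$ outside a set of $\D$-mass $\alpha$. Level sets of $q$ are then confidence sets. With coverage slack $\gamma$, their log-volume is within $\frac12\log d+O_\eps((k/\gamma)^\eps)$ of that of the best union of $k$ balls with radii in a given range (Corollary~\ref{cor:sets}).

\subsection{Related work}

For well-specified spherical mixtures, spectral clustering \cite{VW04} was followed by algorithms based on higher moments \cite{HL18,KSS18,DKS18,LL22}; see \cite{DD26} for recent work on density estimation without separation. Robust algorithms \cite{DKKLMS16,BDJKKV22} allow $\D$ to be close to a mixture in total variation. They give no guarantee when $\D$ is far from every mixture. In list-decodable learning \cite{CSV17} most of the data are arbitrary, but the cluster to be found must satisfy moment bounds.

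Our proof uses several known ideas. The outer loop is greedy mixture estimation \cite{LB99}, which stops at an approximate form of Lindsay's optimality condition \cite{Lin83}. Bounding the cost of a wrong center by a one-dimensional projection, and inflating the output in high-variance directions, follow \cite{GSSV25}. Setting aside a top eigenspace and copying the coordinates there from a random data point is a technique of \cite{DKKLT21}. Turning a large Hermite tensor into a polynomial test appears in \cite{DKS18}. Random contraction of tensors is a standard rounding device \cite{BKS15,MSS16}; see \cite{HT26} for recent work on finding directions of large moments in arbitrary data. The lower bound uses the hidden-subspace method of \cite{FGRVX17,DKS17,DKS18,DKPZ21}. The main new ingredient is the density increment of Section~\ref{sec:enrich}, which needs no assumption on the cluster.

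\subsection{Technical overview}

\paragraph{Challenging a density.} Suppose that an unknown Gaussian $\N(c,\I)$ exceeds our current density $q$ by a factor $e^{f/2}$ on an $\alpha$ fraction of the data, the \emph{inliers}. We do not need to find $c$. It suffices to find any density that exceeds $q$ by a factor $\theta$ on mass $8/\theta$, because mixing it into $q$ lowers the log-loss. That mass may consist entirely of outliers.

\paragraph{Moment bounds from failure.} We maintain a center $m$ and a set $T$ containing many inliers. On $T$, the Gaussian $\N(m,\I)$ falls short of $e^{f/2}q$ by a factor at most $e^{F/2}$. If a polynomial is large on much of $T$, then restricting $\N(m,\I)$ to the region where it is large makes up this deficit, and we are done. So we may assume that every degree-$j$ polynomial we examine has second moment at most $O(F)^j$ times its Gaussian value. This holds on every large subset of $T$, including the unknown inliers, and it replaces the usual distributional assumption.

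\paragraph{Reducing the deficit.} In particular, $T$ has few directions of large variance. If the deficit of the inliers comes from these directions, we move $m$ within their span and $F$ drops. This alone brings $F$ from $O(d)$ to $\mathrm{poly}(1/\alpha)$.

\paragraph{Enriching the inliers.} Otherwise the inliers have a large mean in a direction $v$ of small variance. The order-$t$ Hermite tensor of $T$ is then weakly correlated with $v^{\otimes t}$. Contracting it against a random inlier multiplies this correlation, unless the contraction also increases the norm of the tensor. A correlation cannot exceed $1$, so the norm must increase at some step. The squared norm of that contraction is a quadratic form which is large on inliers and small on $T$. Thresholding it raises the fraction of inliers by a factor $\alpha^{-\Omega(1/t)}$. Either step decreases the ratio of $F$ to the inlier fraction, so $t$ steps suffice.

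\section{Preliminaries}

\subsection{Notation}

Throughout, $d,k,R\ge2$, logarithms are natural, and $C$ denotes absolute constants. Runtimes count real arithmetic operations, and we allow exact eigendecompositions. For a finite multiset $U$, $\E_U$ and $\Pr_U$ refer to a uniform element. Matrices and tensors carry the Frobenius norm unless marked otherwise. For a symmetric tensor $\A$, its contraction with $y$ in one mode is $\A[y]$.

The density of $\N(c,\sigma^2\I)$ is $\phi_{c,\sigma}$, and $\phi_c=\phi_{c,1}$. We write $\norm{P}_m^2=\E_{\N(m,\I)}P^2$. A \emph{subdensity} is a nonnegative function with integral at most $1$. Our algorithm outputs an explicit subdensity; normalizing it can only lower its regret. The \emph{code length} of $g$ is
\[
\ell_g(x)=-2\log g(x)-d\log2\pi .
\]
For $\N(m,\Sigma)$ it equals $(x-m)^\top\Sigma^{-1}(x-m)+\log\det\Sigma$.

\subsection{Useful facts}

Let $\He_t$ be the monic probabilists' Hermite polynomial. For $y$ in a Euclidean space $W$, let $\HH_t(y)$ be the symmetric tensor with $\ip{\HH_t(y)}{v^{\otimes t}}=\He_t(\ip yv)$ for all unit $v\in W$. Its entries are products of Hermite polynomials of the coordinates of $y$. For symmetric $\A$ and standard Gaussian $y$ on $W$,
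\begin{equation}\label{eq:iso}
\E\ip{\A}{\HH_t(y)}^2=t!\,\norm{\A}^2 .
\end{equation}

\begin{fact}\label{fact:he}
For even $t\ge2$ and all $z\in\R$, $\He_t(z)\ge(z^2/2)^{t/2}-2(8t)^{t/2}$.
\end{fact}
\begin{proof}
The zeros of $\He_t$ are symmetric and lie in $[-2\sqrt t,2\sqrt t]$ \cite{Sze39}. So $\He_t(z)=\prod_{i\le t/2}(z^2-z_i^2)$ with $z_i^2\le4t$. If $z^2\ge8t$, each factor is at least $z^2/2$. Otherwise each factor, and also $z^2/2$, is at most $8t$ in absolute value.
\end{proof}

\begin{fact}\label{fact:poly}
Let $j\ge2$, let $P\ne0$ have degree at most $j$, and let $h=\frac j{2e}(|P|/\norm P_m)^{2/j}$. Then $\Pr_{\N(m,\I)}[h\ge\lambda]\le e^{-\lambda}$ for all $\lambda\ge j$. Moreover, $h(x)\le400jd$ whenever $\norm{x-m}^2\le25d$.
\end{fact}
\begin{proof}
Assume $\norm P_m=1$. Gaussian hypercontractivity \cite{OD14} gives $\E|P|^s\le s^{js/2}$ for $s\ge2$. Markov's inequality with $s=2\lambda/j$ proves the first claim. For the second, let $\{h_a\}$ be the orthonormal Hermite basis on $\R^d$. Mehler's formula \cite{Sze39} states that for $\rho\in(0,1)$,
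\[
\sum_a\rho^{|a|}h_a(z)^2=(1-\rho^2)^{-d/2}\exp\Big(\frac{\rho\norm z^2}{1+\rho}\Big).
\]
Take $\rho=1/(2d)$. By Cauchy--Schwarz, $P(x)^2\le\sum_{|a|\le j}h_a(x-m)^2\le2e^{13}(2d)^j$.
\end{proof}

\subsection{Challenging a density}\label{sec:setup}

Until the end of Section~\ref{sec:challenge}, fix $\alpha\in(0,\frac12]$, an even $t\ge2$, a multiset $X\subset\R^d$ of $n$ points with empirical measure $\nu$, and a positive function $q$. Let $C_1\ge1$ be the absolute constant of Lemma~\ref{lem:moments}, which does not depend on $C_2$. Let $C_2$ be a sufficiently large constant in terms of $C_1$. Set
\begin{gather*}
F_1=(C_2/\alpha)^{16},\qquad \Phi_0=(C_2/\alpha)^{18},\qquad K=C_2\,t\,\Phi_0^{2/t},\qquad f=f(\alpha,t)=2K^{30},\\
\beta=\Phi_0^{-19}K^{-9},\qquad \Lambda=400td,\qquad B=16(\Lambda+1)^{t+1}/\beta .
\end{gather*}
Since $\Phi_0\le K^{t/2}$ and $t\le K$, we have $\log(16/\beta)\le20K^2$. Hence
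\begin{equation}\label{eq:params}
\beta\ge16e^{-f/4},\qquad f\le Ct^{30}\alpha^{-1080/t},\qquad B\le(td)^{O(t)}\alpha^{-O(1)} .
\end{equation}

\begin{definition}[Challenger]
A subdensity $g$ is a \emph{challenger} if $\nu\{g\ge\theta q\}\ge8/\theta$ for some $\theta\in[8,B]$.
\end{definition}

Define the \emph{budget} $b(x)=\ell_q(x)-f$. We assume that for some unknown $c\in\R^d$, the set of \emph{inliers}
\begin{equation}\label{eq:inliers}
S^*=\{x\in X:\phi_c(x)\ge e^{f/2}q(x)\}=\{x\in X:\norm{x-c}^2\le b(x)\}
\quad\text{has}\quad\nu(S^*)\ge\alpha .
\end{equation}
The goal is a short list of subdensities that contains a challenger. We \emph{emit} a subdensity by adding it to this list.

\begin{lemma}\label{lem:win}
Let $g$ be a subdensity and $s\in\R$. If $\ell_g\le b-s$ on a set $U\subseteq X$ with $\nu(U)\ge\max(8e^{-(f+s)/2},8/B)$, then $g$ is a challenger.
\end{lemma}
\begin{proof}
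Take $\theta=8/\nu(U)\in[8,B]$. On $U$ we have $g/q\ge e^{(f+s)/2}\ge\theta$.
\end{proof}

\begin{definition}[State]
A \emph{state} is a triple $(T,m,F)$ with $T\subseteq X$, $m\in\R^d$ and $0<F\le20d$, such that every $x\in T$ satisfies $0\le b(x)\le5d$ and $\norm{x-m}^2\le b(x)+F$. It is \emph{active} if $F>f/2$. We write $S=S^*\cap T$.
\end{definition}

By Lemma~\ref{lem:win} with $s=-f/2$, if a state is inactive and $\nu(T)\ge\beta$, then $\phi_m$ is a challenger.

\section{Reducing the deficit: $\Recenter$}

Section~\ref{sec:screen} derives moment bounds from the absence of a challenger. Section~\ref{sec:recenter} uses them to move the center.

\subsection{Screening polynomials}\label{sec:screen}

Let $P$ have degree at most $j\in\{2,t\}$, and let $h$ be as in Fact~\ref{fact:poly}. To \emph{screen} $P$ at a state $(T,m,F)$ is to emit
\[
g_\lambda=e^\lambda\,\phi_m\,\mathbf 1\{h\ge\lambda\}\qquad\text{for all integers }\lambda\in[j,\Lambda].
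\]
These are subdensities by Fact~\ref{fact:poly}. We say $P$ \emph{passes} if none of them is a challenger. The zero polynomial emits nothing and passes. Quadratics are always screened with $j=2$.

\begin{lemma}\label{lem:moments}
If $P$ passes at an active state, then every $U\subseteq T$ with $\nu(U)\ge\beta$ satisfies
\[
\E_UP^2\le(C_1F)^j\norm P_m^2 .
\]
\end{lemma}
\begin{proof}
On $T\cap\{h\ge\lambda\}$ we have $\ell_{g_\lambda}\le b+F-2\lambda$. By Lemma~\ref{lem:win}, this set has mass at most $8e^{-f/2}e^{F/2-\lambda}+8/B$. Note that $F>f/2\ge t$. Dividing by $\nu(U)\ge\beta$, we get for all integers $\lambda\in[F,\Lambda]$
\[
\Pr_U[h\ge\lambda]\le e^{-\lambda/2}+(\Lambda+1)^{-t-1}.
\]
On $T$ we have $\norm{x-m}^2\le25d$, so $h\le\Lambda$ by Fact~\ref{fact:poly}. Therefore
\[
\E_Uh^j\le(F+1)^j+\sum_{F\le\lambda\le\Lambda}(\lambda+1)^j\Pr_U[h\ge\lambda]\le(F+1)^j+(Cj)^j+1 .
\]
The claim follows from $j\le F$ and $P^2\le(eh)^j\norm P_m^2$.
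\end{proof}

The operation $\Split(L)$ acts on a state with $F/L\ge2$. It computes $\M=\E_T(x-m)(x-m)^\top$ and screens the quadratic $P_\M(x)=\ip{\M-\I}{\HH_2(x-m)}$. It lets $\Pi$ be the projector onto the eigenvectors of $\M$ with eigenvalue above $F/L$, and defines $y(x)=(\I-\Pi)(x-m)$. By construction,
\begin{equation}\label{eq:var}
\E_T\,yy^\top\preceq(F/L)\,\I .
\end{equation}

\begin{lemma}\label{lem:rank}
If the state is active, $\nu(T)\ge\beta$, and $P_\M$ passes, then $\mathrm{rank}(\Pi)\le8C_1^2L^2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:moments} and \eqref{eq:iso}, $\norm{\M-\I}^2=\E_TP_\M\le\sqrt2\,C_1F\norm{\M-\I}$. So $\norm{\M-\I}^2\le2C_1^2F^2$. Each eigenvalue above $F/L\ge2$ contributes at least $(F/2L)^2$ to the left side.
\end{proof}

The following quantities are used only in the analysis. Let $c^\perp=(\I-\Pi)(c-m)$, and let $u=c^\perp/\norm{c^\perp}$, with $u=0$ if $c^\perp=0$. Put
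\[
Z(x)=\max(\ip{y(x)}u,0),\qquad w(x)=\norm{\Pi(x-c)}^2 .
\]
We have $\norm y^2-\norm{y-c^\perp}^2=2\norm{c^\perp}\ip yu-\norm{c^\perp}^2\le Z^2$, and $\norm{y-c^\perp}^2=\norm{x-c}^2-w$. Thus
\begin{equation}\label{eq:perp}
\norm{y(x)}^2\le b(x)-w(x)+Z(x)^2\qquad\text{for all }x\in S^*.
\end{equation}

\subsection{Analysis of $\Recenter$}\label{sec:recenter}

\begin{algorithm}[H]
\caption{$\Recenter(G)$, run after $\Split(L)$}
\begin{algorithmic}[1]
\STATE Draw $x_0\sim\nu$ and set $m'=m+\Pi(x_0-m)$
\STATE Emit the density $g$ of $\N(m',\I+7\Pi)$
\RETURN $(T',m',25G)$, where $T'=\{x\in T:\norm{x-m'}^2\le b(x)+25G\}$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:recenter}
Assume the hypotheses of Lemma~\ref{lem:rank}, and let $17C_1^2L^2\le G\le F/25$. Let $S'\subseteq S$ have $\nu(S')\ge\beta$ and $Z^2\le G$ on $S'$. With probability at least $\nu(S')/2$, either $g$ is a challenger or $\nu(S'\cap T')\ge(1-1/G)\,\nu(S')$.
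\end{lemma}
\begin{proof}
We use the orthogonal decomposition $x-m'=y(x)+\Pi(x-x_0)$. Let $S_+=\{x\in S':w(x)>6G\}$.

Suppose $\nu(S_+)\le\nu(S')/G$. With probability at least $\nu(S')/2$ we have $x_0\in S'\setminus S_+$. Then each $x\in S'\setminus S_+$ has $\norm{\Pi(x-x_0)}^2\le24G$, so $x\in T'$ by \eqref{eq:perp}.

Suppose instead $\nu(S_+)>\nu(S')/G$. Let $w_*$ be a median of $w$ on $S_+$, and let $U=\{x\in S_+:w(x)\ge w_*\}$, so that $\nu(U)\ge\beta/(2G)$. With probability at least $\nu(S')/2$ we have $w(x_0)\le w_*$. Then $\norm{\Pi(x-x_0)}^2\le4w(x)$ on $U$. Lemma~\ref{lem:rank} gives $\mathrm{rank}(\Pi)\log8\le G$. So on $U$,
\[
\ell_g=\norm y^2+\tfrac18\norm{\Pi(x-x_0)}^2+\mathrm{rank}(\Pi)\log8\le b-\tfrac w2+2G\le b-G .
\]
Finally, $\beta/(2G)\ge8e^{-(f+G)/2}$ by \eqref{eq:params}, and $\beta/(2G)\ge8/B$ since $G\le\Lambda$. Lemma~\ref{lem:win} shows that $g$ is a challenger.
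\end{proof}

\section{Beyond second moments: $\Enrich$}\label{sec:enrich}

Lemma~\ref{lem:recenter} needs $Z$ to be small on many inliers. Section~\ref{sec:contract} handles the opposite case, and Section~\ref{sec:challenge} combines the two.

\subsection{Analysis of $\Enrich$}\label{sec:contract}

All tensors in this subsection are over the range of $\I-\Pi$.

\begin{algorithm}[H]
\caption{$\Enrich$, run after $\Split(K^{14})$}
\begin{algorithmic}[1]
\STATE Set $\A_0=\E_T\HH_t(y(x))$ and screen the degree-$t$ polynomial $\ip{\A_0}{\HH_t(y(x))}$
\FOR{$j=0,\dots,t-1$}
\STATE Screen the quadratic $\tau_j(x)=\norm{\A_j[y(x)]}^2/\norm{\A_j}^2$
\STATE If $j=t-1$ or a fair coin shows heads, \textbf{return} $(T',m,F)$, where $T'=\{x\in T:\tau_j(x)\ge F/(4K^4)\}$
\STATE Draw $x_{j+1}\sim\nu$ and set $\A_{j+1}=\A_j[y(x_{j+1})]$
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:enrich}
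Consider an active state, and let $G=F/K$ and $U=\{x\in S:Z(x)^2>G\}$. Suppose that $\nu(U)\ge\max(\beta,\ \nu(S)/2,\ \nu(T)/\Phi_0)$. With probability at least $(\beta K^{-4t-3}/2)^t$, either $\Enrich$ emits a challenger, or
\[
\nu(T')\le4K^{-10}\nu(T)\qquad\text{and}\qquad\nu(S\cap T')\ge K^{-9}\nu(S).
\]
\end{lemma}
\begin{proof}
We may assume that each polynomial passes when it is screened, since otherwise a challenger has been emitted. Let $\mu=\E_Uy$. Then $\norm\mu\ge\ip\mu u\ge\sqrt G$. Put $v=\mu/\norm\mu$ and
\[
\psi_j=\frac{\ip{\A_j}{v^{\otimes(t-j)}}^2}{\norm{\A_j}^2}\in[0,1].
\]

\emph{Initial correlation.} Let $a=\nu(U)/\nu(T)\ge1/\Phi_0$. By Fact~\ref{fact:he} and Jensen's inequality on $U$,
\[
\ip{\A_0}{v^{\otimes t}}=\E_T\He_t(\ip yv)\ge a(G/2)^{t/2}-2(8t)^{t/2}\ge\tfrac a2(G/2)^{t/2}.
\]
The last step holds because $G\ge K$ implies $(G/16t)^{t/2}\ge4\Phi_0$. In particular $\A_0\ne0$. By Lemma~\ref{lem:moments} and \eqref{eq:iso},
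\[
\norm{\A_0}^2=\E_T\ip{\A_0}{\HH_t(y)}\le(C_1F)^{t/2}\sqrt{t!}\,\norm{\A_0},
\]
so $\norm{\A_0}^2\le(C_1tF)^t$. Since $K^t=(C_2t)^t\Phi_0^2$, these bounds give
\[
\psi_0\ge\Phi_0^{-2}(4C_1tK)^{-t}\ge K^{-2t}.
\]

\emph{Bounds on the scores.} Each $\tau_j$ is a positive semidefinite quadratic form in $y$ with trace $1$, so $\norm{\tau_j}_m^2\le3$. By \eqref{eq:var} and Lemma~\ref{lem:moments},
\begin{equation}\label{eq:tau}
\E_T\tau_j\le FK^{-14},\qquad\E_U\tau_j^2\le3C_1^2F^2 .
\end{equation}
Call step $j$ \emph{ready} if $\E_U\tau_j\ge\kappa$, where $\kappa=G/(2K^3)=F/(2K^4)$.

\emph{Steps that are not ready.} Suppose $\psi_j\ge K^{-2t}$ and step $j$ is not ready. Define
\[
\rho(x)=\frac{\ip{\A_j[y(x)]}{v^{\otimes(t-j-1)}}^2}{\norm{\A_j}^2}\le\tau_j(x),
\qquad\text{so that}\qquad
\psi_{j+1}=\frac{\rho(x_{j+1})}{\tau_j(x_{j+1})}.
\]
The function $\rho$ is the square of a linear form in $y$, and $\E_Uy=\norm\mu v$. Jensen's inequality gives $\E_U\rho\ge\norm\mu^2\psi_j\ge G\psi_j$. Let $\mathcal E=\{x\in U:\rho(x)>K^3\psi_j\tau_j(x)\}$. Points outside $\mathcal E$ contribute at most $K^3\psi_j\kappa=G\psi_j/2$ to $\E_U\rho$. By Cauchy--Schwarz and \eqref{eq:tau},
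\[
\Pr_U[\mathcal E]\ge\frac{(G\psi_j/2)^2}{3C_1^2F^2}=\frac{\psi_j^2}{12C_1^2K^2}\ge K^{-4t-3}.
\]
So with probability at least $\beta K^{-4t-3}$, the next draw gives $\A_{j+1}\ne0$ and $\psi_{j+1}>K^3\psi_j$.

This cannot happen $t$ times, as it would give $\psi_t>K^t$. Hence, as long as the draws land in the sets $\mathcal E$, some step $j\le t-1$ is ready. With the claimed probability the draws do so, and the coins stop the loop at the first ready step.

\emph{The ready step.} Here $T'=\{x\in T:\tau_j(x)\ge\kappa/2\}$. Markov's inequality and \eqref{eq:tau} give $\nu(T')\le4K^{-10}\nu(T)$. The Paley--Zygmund inequality gives
\[
\Pr_U[\tau_j\ge\kappa/2]\ge\frac{(\kappa/2)^2}{3C_1^2F^2}=\frac1{48C_1^2K^8}.
\]
Since $\nu(U)\ge\nu(S)/2$, it follows that $\nu(S\cap T')\ge K^{-9}\nu(S)$.
\end{proof}

\subsection{Analysis of $\Challenge$}\label{sec:challenge}

\begin{algorithm}[H]
\caption{$\Challenge(X,q,\alpha,t)$}
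\begin{algorithmic}[1]
\STATE Draw $m\sim\nu$ and emit the density of $\N(m,8\I)$
\STATE Set $F=20d$ and $T=\{x\in X:0\le b(x)\le5d,\ \norm{x-m}^2\le b(x)+F\}$
\WHILE{$F>\max(f/2,F_1)$}
\STATE Run $\Split(F^{1/4})$, then update the state by $\Recenter(F^{7/8})$
\ENDWHILE
\FOR{at most $t$ rounds, while $F>f/2$}
\STATE Run $\Split(K^{14})$, then update the state by $\Recenter(F/K)$ or $\Enrich$, chosen by a fair coin
\ENDFOR
\STATE Emit $\phi_m$
\end{algorithmic}
\end{algorithm}

If a step is undefined, because $T$ is empty or some $\A_j$ is zero, the algorithm stops with the list it has.

\begin{proposition}\label{prop:challenge}
Under \eqref{eq:inliers}, $\Challenge$ emits a challenger with probability at least $d^{-O(1)}(\alpha/t)^{O(t^2)}$. Given the values of $q$ on $X$, it runs in time $n(td)^{O(t)}$.
\end{proposition}
\begin{proof}
\emph{Correctness.} We follow the run on which each random choice is favorable, and multiply the conditional probabilities. We may assume that no challenger is emitted before Line 9. It then suffices to reach an inactive state with $\nu(S)\ge\beta$.

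\emph{Initialization.} Let $S_+=\{x\in S^*:b(x)>5d\}$, and suppose first that $\nu(S_+)\ge\alpha/2$. Let $b_*$ be a median of $b$ on $S_+$. With probability at least $\alpha/4$, we have $m\in S_+$ and $b(m)\le b_*$. Every $x\in S_+$ with $b(x)\ge b_*$ then has $\norm{x-m}^2\le4b(x)$. Its code length under $\N(m,8\I)$ is at most $b(x)/2+d\log8\le b(x)$. These points have mass at least $\alpha/4\ge\beta$, so Line 1 emits a challenger by Lemma~\ref{lem:win}.

Otherwise, with probability at least $\alpha/2$ we have $m\in S^*\setminus S_+$. Then $S^*\setminus S_+\subseteq T$, and so $\nu(S)\ge\alpha/2$.

\emph{The first loop.} We show by induction that $\nu(S)\ge\alpha/4$ throughout. In an iteration, let $G=F^{7/8}$ and $S'=\{x\in S:Z^2\le G\}$. By \eqref{eq:var}, Markov's inequality and $F>F_1$,
\[
\nu(S\setminus S')\le F^{-1/8}\le\tfrac\alpha4F^{-1/16}\le F^{-1/16}\nu(S).
\]
The conditions on $G$ in Lemma~\ref{lem:recenter} hold since $F>F_1$. So with probability at least $\alpha/16\ge1/F$, the iteration keeps a $1-2F^{-1/16}$ fraction of $S$. It replaces $F$ by $25F^{7/8}\le F^{15/16}$.

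Thus $F^{-1/16}$ at least doubles in each iteration, and its sum over the iterations is at most $2F_1^{-1/16}\le\frac14$. At least half of the initial $S$ survives, which completes the induction. The product of the values of $F$ is at most $(20d)^{16}$, so all iterations are favorable with probability at least $(20d)^{-16}$.

\emph{The second loop.} Define the potential $\Phi=F\,\nu(T)/\nu(S)$. If the loop is entered, then initially $\Phi\le4F_1/\alpha\le\Phi_0$. We claim that a favorable round divides $\Phi$ by at least $\sqrt K$, and divides $\nu(S)$ by at most $K^9$.

Suppose this has held for $i$ rounds and the state is still active. Then $1<F\le\Phi\le\Phi_0K^{-i/2}$, so
\begin{equation}\label{eq:rounds}
K^i<\Phi_0^2,\qquad i<t,\qquad\nu(S)\ge\tfrac\alpha4K^{-9i}\ge\tfrac\alpha4\Phi_0^{-18}\ge2K^9\beta .
\end{equation}
Let $G=F/K$ and $U=\{x\in S:Z^2>G\}$. There are two cases.
\begin{enumerate}
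\item Suppose $\nu(U)\le\nu(S)/2$. Since $F>K^{30}$, we have $17C_1^2K^{28}\le G\le F/25$. So Lemma~\ref{lem:recenter} applies to $S'=S\setminus U$. It keeps a quarter of $S$ and multiplies $F$ by $25/K$. Hence $\Phi$ is multiplied by at most $100/K$.
\item Suppose $\nu(U)>\nu(S)/2$. Then $\nu(U)/\nu(T)\ge F/(2\Phi)\ge1/\Phi_0$, so Lemma~\ref{lem:enrich} applies. It keeps a $K^{-9}$ fraction of $S$, and multiplies $\Phi$ by at most $4/K$.
\end{enumerate}
This proves the claim. By \eqref{eq:rounds}, the state becomes inactive after $r\le t$ rounds, where $K^r\le K\Phi_0^2$, and at that point $\nu(S)\ge\beta$. So Line 9 emits a challenger.

Each round is favorable with probability at least $\frac12(\beta K^{-4t-3}/2)^t$. All $r$ rounds are therefore favorable with probability at least
\[
2^{-O(t^2)}\,\Phi_0^{-19t^2}\,(K^r)^{-(4t+12)t}\ge(\alpha/t)^{O(t^2)} .
\]

\emph{Runtime.} There are $O(t+\log d)$ iterations in total. Each is dominated by forming and contracting a tensor of order $t$.
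\end{proof}

\section{Putting it all together}

\subsection{Dominating every Gaussian}

A \emph{level} is a pair $(\alpha,t)$ as in Section~\ref{sec:setup}. Let $q_0(x)=\frac16(1+\norm x)^{-d-1}$. The integral of $(1+\norm x)^{-d-1}$ equals the volume of the unit ball, which is less than $6$. So $q_0$ is a subdensity.

\begin{proposition}\label{prop:dom}
Let $\E_\D\norm x\le R$, let $\delta\in(0,\frac12)$, and let $\mathcal L$ be a finite set of levels. From samples of $\D$ one can compute a subdensity $\hat q\ge q_0/2$ such that, with probability at least $1-\delta$,
\[
\Pr_{x\sim\D}\Big[\log\frac{\phi_{c,\sigma}(x)}{\hat q(x)}\ge f(\alpha,t)\Big]\le2\alpha
\qquad\text{for all }(\alpha,t)\in\mathcal L,\ c\in\R^d,\ \sigma\in[1,R].
\]
The sample size, the runtime, and the time to evaluate $\hat q$ are at most
\[
\mathrm{poly}\big(|\mathcal L|,\log R,\log\tfrac1\delta\big)\cdot\max_{(\alpha,t)\in\mathcal L}d^{O(t)}(t/\alpha)^{O(t^2)} .
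\]
\end{proposition}
\begin{proof}
Let $B_*,\Lambda_*,t_*$ be the largest values of $B,\Lambda,t$ over $\mathcal L$. Let $\Sigma$ be the set of powers of $1+1/d$ in $[1,2R]$. Start from $q=q_0$, and perform at most
\[
N=\big\lceil B_*\big(\Lambda_*+(d+1)\log(1+R)+2\big)\big\rceil+1
\]
phases of the following form.
\begin{enumerate}
\item Draw a fresh sample $X$ of size $n=\big\lceil CB_*^2\big((d+1)^{t_*}+\log(N/\delta)\big)\big\rceil$.
\item For each level and each $\sigma\in\Sigma$, run $\Challenge$ on the points $X/\sigma$ and the function $\sigma^dq(\sigma\,\cdot)$. Repeat it $d^{O(1)}(t/\alpha)^{O(t^2)}\log(N/\delta)$ times. Rescale each emitted $\tilde g$ to $g=\sigma^{-d}\tilde g(\cdot/\sigma)$, which preserves its ratio to $q$.
\item If some $g$ is a challenger, with parameter $\theta$, replace $q$ by $(1-1/\theta)q+g/\theta$. Otherwise stop.
\end{enumerate}
Challengers are recognized by sorting the values of $g/q$ on $X$. The output is $\hat q=(q+q_0)/2$. The resource bounds follow from \eqref{eq:params} and Proposition~\ref{prop:challenge}.

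\emph{Generalization.} In a phase, $q$ is fixed before $X$ is drawn. Consider the sets
\[
\{x:Q(x)\ge\log q(x)\}\cap\{x:|P(x)|\ge a\},\qquad\deg Q\le2,\quad\deg P\le t_*,\quad a\ge0 .
\]
Each is a fixed Boolean combination of three thresholds of functions from linear spaces of dimension $O((d+1)^{t_*})$. So the class has VC dimension $O((d+1)^{t_*})$. By uniform convergence, with probability $1-\delta/2$, the measures $\nu$ and $\D$ agree to within $1/B_*$ on all these sets in all phases. The class contains $\{g\ge\theta q\}$ for every Gaussian density $g$ and every $g$ that can be emitted.

\emph{Termination.} If $q$ is updated to $q'$, then $\D\{g\ge\theta q\}\ge7/\theta$. We have $q'\ge(1-1/\theta)q$ everywhere, and $q'\ge2(1-1/\theta)q$ on this set. Thus
\[
\E_\D\log\frac{q'}q\ge\log\Big(1-\frac1\theta\Big)+\frac{7\log2}\theta\ge\frac1\theta\ge\frac1{B_*}.
\]
Initially $\E_\D\log q_0\ge-(d+1)\log(1+R)-2$. Every emitted function is at most $e^{\Lambda_*}$, so $\log q\le\Lambda_*$ always. Hence the procedure stops in Step 3 within $N$ phases.

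\emph{The guarantee.} Suppose that in some phase $\D\{\phi_{c,\sigma'}\ge e^{f/2}q\}\ge2\alpha$ for some level, some $c$ and some $\sigma'\in\Sigma$. Since $1/B_*\le\alpha$, condition \eqref{eq:inliers} holds for the rescaled sample. By Proposition~\ref{prop:challenge}, the phase finds a challenger except with probability $\delta/(2N)$. So with probability $1-\delta$ overall, the final $q$ has $\D\{\phi_{c,\sigma'}\ge e^{f/2}q\}<2\alpha$ for all levels, all $c$ and all $\sigma'\in\Sigma$.

Given $\sigma\in[1,R]$, choose $\sigma'\in\Sigma\cap[\sigma,(1+1/d)\sigma]$. Then $\phi_{c,\sigma}\le e\,\phi_{c,\sigma'}$. Since $\hat q\ge q/2$, the inequality $\phi_{c,\sigma}\ge e^f\hat q$ implies $\phi_{c,\sigma'}\ge e^{f/2}q$.
\end{proof}

\subsection{Competing with mixtures}

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1]$, $\delta\in(0,\frac12)$, and $\E_\D\norm x\le R$. Using
\[
d^{O(1/\eps)}\,k^{O(1/\eps^2)}\,\mathrm{poly}\big(\log R,\log\tfrac1\delta\big)
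\]
samples and time, one can compute a subdensity $\hat q$, which can be evaluated within the same time bound, with the following property. With probability at least $1-\delta$, every mixture $p=\sum_{j\le k}\pi_j\phi_{c_j,\sigma_j}$ with all $\sigma_j\in[1,R]$ satisfies
\[
\E_{x\sim\D}\Big[\max\Big(\log\frac{p(x)}{\hat q(x)},\,0\Big)\Big]=O(\eps^{-30}k^\eps).
\]
\end{theorem}
\begin{proof}
Let $s=\min(\lceil1/\eps\rceil,\lceil\log k\rceil)$, $H=(d+4)\log(e+R)$, and $J=\lceil2\log_2H\rceil$. Apply Proposition~\ref{prop:dom} with the levels $(\alpha_i,t_i)$ for $0\le i\le J$, where
\[
\alpha_i=2^{-i}k^{-2},\qquad t_0=2160s,\qquad t_i=4320\quad(i\ge1).
\]
Level $0$ contributes $d^{O(s)}k^{O(s^2)}$ to the resource bound, and the others contribute $\mathrm{poly}(k,d,\log R)$. Write $f_i=f(\alpha_i,t_i)$. By \eqref{eq:params}, $f_0=O(s^{30}k^{1/s})=O(\eps^{-30}k^\eps)$, and $f_i=O(\alpha_i^{-1/4})$ for $i\ge1$.

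Let $Y=\max(\log(p/\hat q),0)$. Since $p\le\max_j\phi_{c_j,\sigma_j}$, a union bound gives $\Pr[Y\ge f_i]\le2k\alpha_i$. Since $p\le1$ and $\hat q\ge q_0/2$, we also have $Y\le(d+4)\log(e+\norm x)$. The function $\log^2(e+z)$ is concave and increasing on $z\ge0$, so $\E Y^2\le H^2$. Splitting according to the first $i$ with $Y<f_i$, and using Cauchy--Schwarz when there is none,
\[
\E Y\le f_0+\sum_{i=1}^J2k\alpha_{i-1}f_i+H\sqrt{2k\alpha_J}\le f_0+O\Big(k\sum_{i\ge1}\alpha_i^{3/4}\Big)+1=f_0+O(1).\qedhere
\]
\end{proof}

\subsection{Confidence sets}

\begin{corollary}\label{cor:sets}
Fix $\eps\in(0,1]$. Let $\E_\D\norm x\le R$ and $\eta,\gamma\in(0,1)$. In time $\mathrm{poly}(d,k/\gamma,\log R)$ one can compute a set $\widehat W$ with the following property. Suppose a union $W$ of $k$ balls with radii in $[\sqrt d,R\sqrt d]$ has $\D(W)\ge\eta+\gamma$. Then with probability at least $0.9$,
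\[
\D(\widehat W)\ge\eta\qquad\text{and}\qquad\vol(\widehat W)\le\sqrt d\,\exp\big(O_\eps((k/\gamma)^\eps)\big)\,\vol(W).
\]
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:dom} with the single level $\alpha=\gamma/(8k)$, $t=1080\lceil1/\eps\rceil$, so that $f=O_\eps((k/\gamma)^\eps)$. On a ball of $W$ with center $c$ and radius $\sigma\sqrt d$, Stirling's formula gives
\[
\phi_{c,\sigma}\ge(2\pi e\sigma^2)^{-d/2}\ge\frac1{C\sqrt d\,\vol(W)}.
\]
Hence $\D\{\hat q\ge\zeta\}\ge\eta+\frac34\gamma$ for $\zeta=e^{-f}/(C\sqrt d\,\vol(W))$. With $O(\gamma^{-2})$ fresh samples, estimate the masses of all superlevel sets of $\hat q$ to within $\gamma/4$. Output $\widehat W=\{\hat q\ge\hat\zeta\}$, for the largest $\hat\zeta$ whose estimated mass is at least $\eta+\gamma/2$. Then $\D(\widehat W)\ge\eta$ and $\hat\zeta\ge\zeta$. Since $\hat q$ is a subdensity, $\vol(\widehat W)\le1/\zeta$.
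\end{proof}

\section{A statistical query lower bound}

An SQ algorithm with tolerance $\xi$ accesses $\D$ only by submitting functions $\chi:\R^d\to[-1,1]$. For each it receives an arbitrary number within $\xi$ of $\E_\D\chi$.

\begin{theorem}\label{thm:sq}
For every integer $t\ge2$ there are $c_t,k_t>0$ such that the following holds for all $k\ge k_t$ and all $d$ sufficiently large in terms of $k$ and $t$. Consider a randomized algorithm that makes at most $\exp(d^{1/5})$ queries of tolerance $d^{-t/8}$ and outputs a subdensity $q$. There are a distribution $\D$ with $\E_\D\norm x^2=d$, a valid oracle for $\D$, and a mixture $p$ of $k$ identity-covariance Gaussians, such that $\E_\D\log(p/q)\ge c_tk^{2/t}$ with probability at least $0.9$.
\end{theorem}
\begin{proof}
Write $\phi$ for the standard Gaussian density in any dimension.

\emph{The distributions.} For $\Delta\ge1$, let $\omega$ be the polynomial of degree at most $t$ with $\int_{-1}^1z^i\omega(z)\,dz=\int_\Delta^{\Delta+1}z^i\,dz$ for $0\le i\le t$. It depends linearly on these moments, so $|\omega|\le C_t\Delta^t$ on $[-1,1]$. Take $\Delta=(k\phi(1)/C_t)^{1/t}$, which is at least $1$ for large $k$. Then
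\[
\pi=\phi+\tfrac1k\big(\mathbf 1_{[\Delta,\Delta+1]}-\omega\mathbf 1_{[-1,1]}\big)
\]
is a probability density on $\R$. It matches the first $t$ Gaussian moments and puts mass at least $1/k$ on $[\Delta,\infty)$.

For a matrix $U$ with orthonormal columns $u_1,\dots,u_{k-1}$, let $\D_U$ have density $L_U\phi$, where $L_U(x)=\prod_j(\pi/\phi)(\ip{u_j}x)$. Then $\E_{\D_U}\norm x^2=d$. Let $p_U=\frac1k(\phi+\sum_j\phi_{\Delta u_j})$. Under $\D_U$, with probability at least $\frac12$ some $j$ has $\ip{u_j}x\ge\Delta$, and then $\phi_{\Delta u_j}(x)\ge e^{\Delta^2/2}\phi(x)$. Thus
\begin{equation}\label{eq:gain}
\E_{\D_U}\log(p_U/\phi)\ge\Delta^2/4-\log k .
\end{equation}

\emph{Correlations.} The quantity $V=\E_\phi(L_U-1)^2$ is finite and depends only on $k$ and $t$. By moment matching,
\[
L_U(x)-1=\sum_{i>t}\ip{\mathbf a_i}{\HH_i(U^\top x)}/\sqrt{i!}
\]
for symmetric tensors $\mathbf a_i$ that do not depend on $U$, with $\sum_i\norm{\mathbf a_i}^2=V$. Hermite orthogonality gives
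\[
\E_\phi(L_U-1)(L_{U'}-1)=\sum_{i>t}\ip{\mathbf a_i}{(U^\top U')^{\otimes i}\mathbf a_i}\le V\norm{U^\top U'}_{\mathrm{op}}^{t+1}.
\]
Two random unit vectors have inner product above $d^{-1/4}/k$ in absolute value with probability at most $2\exp(-\sqrt d/(2k^2))$. So for large $d$ there is a family $\mathcal U$ of $\lceil\exp(d^{1/4})\rceil$ matrices with $\norm{U^\top U'}_{\mathrm{op}}\le d^{-1/4}$ for all distinct pairs. The average $\bar L$ of $L_U$ over any $r$ members of $\mathcal U$ then satisfies
\begin{equation}\label{eq:avg}
\E_\phi(\bar L-1)^2\le V\big(1/r+d^{-(t+1)/4}\big).
\end{equation}

\emph{The queries.} Fix the coins of the algorithm, and answer each query $\chi$ by $\E_\phi\chi$. This determines an output $q$. Let $\xi=d^{-t/8}$. Suppose $r$ members of $\mathcal U$ have $\E_{\D_U}\chi-\E_\phi\chi>\xi$. By Cauchy--Schwarz, $\xi^2$ is at most the right side of \eqref{eq:avg}, so $r\le2V/\xi^2$ for large $d$. The same holds for $-\chi$. Hence all answers are valid for all but $4Vd^{t/4}\exp(d^{1/5})=o(|\mathcal U|)$ members.

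\emph{The output.} Suppose $r\ge2V$ members have $\E_{\D_U}\log(q/\phi)>1$. Their average $\bar L$ has $\E_\phi\bar L^2\le2$ by \eqref{eq:avg}. Since $q$ is a subdensity, Jensen's inequality gives
\[
1<\E_\phi\big[\bar L\log(q/\phi)\big]\le\E_\phi[\bar L\log\bar L]\le\log\E_\phi\bar L^2\le\log2,
\]
a contradiction.

So for a $1-o(1)$ fraction of $U\in\mathcal U$, the answers are valid and, by \eqref{eq:gain},
\[
\E_{\D_U}\log(p_U/q)\ge\Delta^2/4-\log k-1\ge c_tk^{2/t}.
\]
Let the oracle for $\D_U$ answer $\E_\phi\chi$ whenever this is valid, and $\E_{\D_U}\chi$ otherwise. Averaging over the coins yields a single $U$ for which the bound holds with probability at least $0.9$.
\end{proof}

\end{document}
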